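\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fl}{\mathfrak l}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\vol}{vol}

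\title[Spherical symmetry is audible]{Spherical symmetry is audible
for analytic manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an analytic spherically symmetric ball of dimension two or
three with strictly convex boundary is determined by its Neumann spectrum
among all compact analytic manifolds with connected, strictly convex
boundary. The competing manifold need not have any symmetry or be close
to the ball. In dimension three one explicit value of the curvature at
the boundary is excluded, unless the competitor is given by an isotropic
wave speed. The proof rests on a trace formula that separates each family
of whispering gallery modes from the rest of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

We show that the spectrum of a manifold with boundary can force the
manifold to be spherically symmetric. Our model is the closed unit ball
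$B\subset\R^d$, $d\in\{2,3\}$, with the metric
$g_0=c_0^{-2}(|x|)\dd x^2$, where $x\mapsto c_0(|x|)$ is positive and real
analytic on $B$. The principal curvature of $\p B$ and the sectional
curvature of the planes normal to $\p B$ are
\[
 \kappa=(c_0-c_0')(1),\qquad K=(c_0c_0''+c_0c_0'-c_0'^2)(1).
\]
We assume $\kappa>0$. This is the Herglotz condition $(r/c_0)'>0$ at the
single radius $r=1$. Inside the ball there may be trapped rays and
conjugate points, and lengths of periodic rays may coincide. We write
$\spec(g)$ for the Neumann spectrum of the Laplace--Beltrami operator,
with multiplicity. Analytic always means analytic up to the boundary.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact analytic Riemannian manifold with connected,
strictly convex boundary, and suppose $\spec(g)=\spec(g_0)$. If $d=3$,
assume that $K\neq7\kappa^2$ or that $\p M$ is umbilic. Then $(M,g)$ is
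isometric to $(B,g_0)$.
\end{theorem}

The unit sphere is umbilic in every conformally Euclidean metric, and
conformal self-maps of the ball are M\"obius transformations. This gives
the following statement about laterally heterogeneous media.

\begin{corollary}
Let $c\colon B\to(0,\infty)$ be any analytic wave speed with
$\p_r(r/c)>0$ on $\p B$. If $\spec(c^{-2}\dd x^2)=\spec(g_0)$, then
$c\circ\Psi=|\Psi'|\,c_0$ for a M\"obius transformation $\Psi$ of the ball.
\end{corollary}

De Hoop, Ilmavirta and Katsnelson~\cite{HIK1} proved that isospectral
deformations of a radial wave speed \emph{through radial wave speeds} are
trivial, under the Herglotz condition and assumptions on periodic rays.
They later included interfaces~\cite{HIK2} and a second
coefficient~\cite{HIK3}. They raised the question of global uniqueness,
and they stressed that their method needs exact symmetry of every
competitor. The uniqueness theorems of Br\"uning and Heintze~\cite{BH} and
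of Zelditch~\cite{Z1} for surfaces of revolution also compare two symmetric
metrics. Zelditch asked there whether a metric isospectral to an analytic
sphere of revolution must be a metric of revolution.
Theorem~\ref{thm:main} answers the corresponding question for manifolds
with convex boundary.

Uniqueness against competitors without symmetry is known for special
models, such as round spheres of low dimension and nearly circular
ellipses~\cite{HZ}. It is also known for increasing radial potentials if
the spectrum is given for all values of Planck's constant~\cite{DHV}.
Popov and Topalov~\cite{PT} obtained invariants of isospectral deformations
from quasimodes. We know of no earlier result in which one Laplace spectrum
forces a metric to be symmetric with an essentially arbitrary radial
profile.

\begin{remark}
When $d=2$ the boundary is automatically connected, since the heat trace
gives the Euler characteristic. We do not know whether analyticity, the
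convexity of $\p M$, or the condition $K\ne7\kappa^2$ can be dropped. We
make no claim about the length spectrum alone.
\end{remark}

The proof has three ingredients:
\begin{itemize}
\item The $n$th family of whispering gallery modes is governed by a
pseudodifferential operator $A_n$ on $\p M$. Its symbol depends on $n$
only through the $n$th zero $-a_n$ of $\mathrm{Ai}'$.
\item A trace formula extracts the asymptotics of each $A_n$ from
$\spec(g)$.
\item Comparing powers of $a_n$ shows that each normal derivative of $g$
has variance zero on the unit cosphere bundle of $\p M$.
\end{itemize}

\subsection*{Outline of the proof}
In section~\ref{sec:modes} we construct $A_n$ and state the trace formula.
The construction is a Born--Oppenheimer version of the classical boundary
layer method of Babich, Buldyrev and Lazutkin~\cite{BB}; see \cite{BDM} for
radial media. Section~\ref{sec:trace} proves the trace formula. Spectral
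invariants from rays near the boundary go back to Marvizi and
Melrose~\cite{MM}, and a normal form based on whispering gallery modes is
suggested in~\cite{Z2}. Section~\ref{sec:unique} proves
theorem~\ref{thm:main}. The necessary facts about the Airy operator are in
appendix~\ref{app:airy}.

\section{Broken Rays and Whispering Gallery Modes}\label{sec:modes}

Throughout, $(M,g)$ is compact and analytic of dimension $d=m+1$, and
$\Gamma=\p M$ is connected and strictly convex. We denote by $\Delta\ge0$
the Laplacian of the induced metric $g_\Gamma$, by $\Phi^t$ its geodesic
flow, and by $\av{\cdot}$ the Liouville average over $S^*\Gamma$.

\subsection{Boundary normal coordinates}
Near $\Gamma$ we have $g=\dd y^2+g_y$. The dual metric of $g_y$ is a
quadratic form
\[
 r(y)=r_0+yr_1+y^2r_2+\cdots\quad\text{on }T^*\Gamma,\qquad r_1=2\,\II>0.
\]
Let $J=\dd\vol_{g_y}/\dd\vol_{g_\Gamma}$. In a collar we multiply functions
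by $J^{1/2}$ and use the measure $\dd y\dd\vol_{g_\Gamma}$. The Neumann
Laplacian $P\geq0$ of $M$ becomes
\begin{equation}\label{eq:P}
 P=D_y^2+R(y),\qquad \p_yu=\sigma u\ \text{ at }y=0,\qquad
 \sigma=-\tfrac12\tr\II .
\end{equation}
Here $R(y)=\sum y^iR_i$ is the tangential operator
\begin{equation}\label{eq:R}
 R(y)=\nabla^*r(y)\nabla+J^{-1/2}\big((\p_y^2-\nabla^*r(y)\nabla)J^{1/2}\big).
\end{equation}

The model is $g_0=\dd y^2+f(y)^2g_{\Gamma_0}$, $0\le y<y_*$, where
$\Gamma_0$ is a round sphere or a circle, $f(0)=1$ and $f(y_*)=0$. We
write $\Delta_0$ for the Laplacian of $\Gamma_0$ and
\[
 f^{-2}=\sum\rho_iy^i,\qquad \rho_1=2\kappa,\qquad\rho_2=K+3\kappa^2 .
\]

\subsection{Broken rays near the boundary}

\begin{lemma}\label{lma:rays}
Fix $T>0$ and consider broken rays of length $\ell\in[T/2,T+1]$.
\begin{enumerate}
\item[(a)] If one reflection angle of such a ray is small, then all are
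comparable to $1/q$, where $q$ is the number of chords. Limits of such rays
as $q\to\infty$ are geodesics of $\Gamma$.
\item[(b)] For large $q$, the initial data of rays whose first $q$ chords
have total length $\ell$ form an analytic graph $\Sigma_{q,\ell}$ over
$S^*\Gamma$. At no point of it is the differential of the $q$th iterate of
the billiard map the identity.
\item[(c)] For each $q_0$, only finitely many $\ell$ are lengths of closed
geodesics of $\Gamma$ or of periodic rays with at most $q_0$ reflections.
\end{enumerate}
\end{lemma}

\begin{proof}
Describe a ray leaving $\Gamma$ by its tangential direction
$z\in S^*\Gamma$ and its angle $\vartheta$ with $\Gamma$. The implicit
function theorem, applied to $y(t)/t$, shows that the billiard map is
analytic up to $\vartheta=0$. The chord has length
$2\vartheta/\II(z)+O(\vartheta^2)$, and $z$ advances by this amount along
the flow, up to $O(\vartheta^2)$. The new angle is
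$\vartheta+\beta(z)\vartheta^2+O(\vartheta^3)$ for some function $\beta$.
So $\log\vartheta$ changes at a bounded rate per unit length, which
gives~(a).

In the variables $(z,\varrho=q\vartheta)$ the map is an Euler step of size
$1/q$, with error $O(q^{-2})$ in $C^1$, for a vector field along which
length grows at rate $2\varrho/\II$ and $\dot\varrho=\beta\varrho^2$. Its
$q$th iterate and the total length therefore converge in $C^1$ to those of
the time one flow. After length $L$ this flow has reached
$(\Phi^Lz,\varrho\,G(z,L))$ with $G>0$ independent of $\varrho$. The length
at time one thus satisfies $\varrho=\int_0^L\II/(2G)$, so
$\p_\varrho L>0$. This proves (b).

The closed curves in (c) form compact sets. Locally they are the critical
points of analytic length functions on finite-dimensional spaces of
polygons, and such functions have locally finitely many critical values.
\end{proof}

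\subsection{Effective operators on the boundary}
Let $a_1<a_2<\cdots$ be the Neumann eigenvalues of $\cH=D_Y^2+Y$ on
$[0,\infty)$, with real normalized eigenfunctions $w_n$. We often write
$a=a_n$. The moments $M_j(a)=\int Y^jw_n^2\dd Y$ are Laurent polynomials in
$a$, and
\[
 M_2=\frac{8a^2}{15}+\frac1{5a};
\]
see lemma~\ref{lma:airy}.

Let $\Psi^p$ be the pseudodifferential operators on $\Gamma$ whose symbols
expand in homogeneous terms of degrees $p,p-\frac13,\dots$. Let
$\mathcal P^p$ be the operators from $\Gamma$ to the collar with local
symbols $|\xi|^{1/3}k(x,\xi;|\xi|^{2/3}y)$, where $k$ is such a symbol of
order $p$ with values in $\mathcal S([0,\infty))$. Multiplication by $y$
lowers the order by $\frac23$, and $\p_y$ raises it by $\frac23$. Tangential
compositions follow the usual rules, and
$(\mathcal P^p)^*\mathcal P^{p'}\subset\Psi^{p+p'}$. These operators are
smoothing in $y>0$, so we may cut them off inside the collar. We write
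$\equiv$ for equality modulo smoothing operators. Put
\[
 b=r_1^{2/3},\qquad\Lambda=(R_1+C)^{1/3},
\]
with $C$ so large that $R_1+C>0$.

\begin{definition}
A \emph{whispering pair} of index $n$ consists of $U_n\in\mathcal P^0$ with
principal symbol $b^{1/4}w_n(b^{1/2}y)$ and a self-adjoint $A_n\ge0$ in
$\Delta+a_n\Lambda^2+\Psi^{2/3}$, such that
\[
 PU_n\equiv U_nA_n,\qquad(\p_y-\sigma)U_n|_{y=0}=0,\qquad U_n^*U_n\equiv1 .
\]
\end{definition}

If $n\ne n'$ then $U_n^*U_{n'}\equiv0$. Indeed, this operator intertwines
$A_n$ and $A_{n'}$, so its leading symbol is annihilated by
$(a_n-a_{n'})b$.

Let $\cX$ be the Hamilton field of $r_0$, and set
\begin{equation}\label{eq:es}
 e=b^{-1}\Big(r_2-\tfrac1{12}\cX^2\log r_1+\tfrac1{36}(\cX\log r_1)^2\Big),
 \qquad s=\sigma b^{1/2}.
\end{equation}

\begin{lemma}\label{lma:pairs}
There are whispering pairs for which the Weyl symbol of $A_n-\Delta$ is
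$ab+b_1+b_2$ modulo order $-\frac13$. Here
\[
 b_1=M_2(a)e+s/a,
\]
and $b_2$ has order zero. It is a Laurent polynomial in $a$ whose $a^{-3}$
coefficient is $-(e/5+s)^2/(2b)$.
\end{lemma}

\begin{proof}
We first describe an iteration. Suppose that $U$ and $A$ have the
prescribed leading terms, that $PU-UA$ has order $p\le1$, and that the
error in the boundary condition has order $p-\frac13$. Add to $U$ an
element of $\mathcal P^{p-4/3}$ with symbol $k$, and to $A$ an element of
$\Psi^p$ with symbol $\alpha$. Commutation with $\Delta$ raises the order
only by one, so the leading errors change by
\[
 (D_y^2+yr_1-ab)k-\alpha\,b^{1/4}w_n(b^{1/2}y)\qquad\text{and}\qquad\p_yk|_{y=0}.
\]
Since $ab$ is a simple eigenvalue, we can choose $k$ and $\alpha$ to cancel
both errors. Asymptotic summation and a smoothing correction of the
boundary values give $PU\equiv UA$ and the boundary condition. Now
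$U^*UA\equiv U^*PU$ is symmetric. Replacing $U$ by $U(U^*U)^{-1/2}$,
conjugating $A$ accordingly and changing it by a smoothing operator gives a
whispering pair, once we check that $A$ has no term of order one.

To compute $A$ we make two unitary conjugations before iterating. Let
$G=\frac12(YD_Y+D_YY)$. The first is by $e^{\ii G\log\Lambda}$, which sends
$v(Y)$ to $\Lambda^{1/2}v(\Lambda y)$. By the commutator expansion it turns
$P$ into
\[
 \Delta+\Lambda^2\cH+\ii[\Delta,\log\Lambda]\,G+\Op(r_2/b)Y^2+(\text{order}\le0),
\]
and the boundary condition into
$\Lambda^2\p_Yv=\Lambda^{1/2}\sigma\Lambda^{1/2}v$. The coefficient of $G$
has symbol $\frac13\cX\log r_1$. Since $\ii[\cH,Y^2]=4G$, this term is
removed by conjugating with the asymptotic series $\exp(\ii\Op(\nu)Y^2)$,
where $\nu=-\cX\log r_1/(12b)$ has order $-\frac13$. The boundary condition
is unchanged, and the coefficient of $Y^2$ becomes
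$r_2/b+\cX\nu+\frac13\nu\cX\log r_1=e$. Modulo order $-\frac13$ we arrive at
\[
 \Delta+\Lambda^2\cH+\Op(e)Y^2+Z_0,\qquad\Lambda^2\p_Yv=\Op(s)v .
\]
Here $Z_0$ is a combination of $1$, $Y^3$, $G^2$ and $\cH Y^2+Y^2\cH$ with
coefficients of order zero that do not depend on $n$.

Multiplication by $w_n$ exactly intertwines $\Delta+\Lambda^2\cH$ with
$\Delta+a\Lambda^2$. The first correction to it has order $-\frac23$, and
its subleading terms affect $A$ only at order $-\frac13$. Down to order zero
the iteration is therefore ordinary perturbation theory. It gives the
stated $b_1$. It gives $b_2$ as the sum of $(Z_0w_n,w_n)$ and $b^{-1}$ times
the second order coefficient in lemma~\ref{lma:airy}(b). The first summand
is a polynomial in $a$, because $(G^2w_n,w_n)=aM_2-M_3+\frac34$.
\end{proof}

For the warped product $\tilde g=\dd y^2+f(y)^2g_\Gamma$ the operator $R(y)$
is a function of $y$ and $\Delta$. The construction can then be done within
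functions of $\Delta$. It gives a pair $(\tilde U_n,\lambda_n(\Delta))$,
where
\[
 \lambda_n(\mu)=\mu+a_n\rho_1^{2/3}\mu^{2/3}+O(\mu^{1/3})
\]
is a symbol that does not depend on $g_\Gamma$. For the model we use
$\lambda_n(\Delta_0)$.

\subsection{The trace formula}

\begin{proposition}\label{prop:trace}
Suppose that $\Phi^T=\mathrm{id}$ for some $T>0$. Let $\theta>0$, and
choose any whispering pairs. If $N$ is large enough and
$\psi\in C_c^\infty(\R)$ is supported close enough to $1$, then
$F_h(\omega)=\psi(h\omega)e^{-\ii(T\omega-\theta\omega^{1/3})}$ satisfies
\[
 \Tr F_h(\sqrt P)=\sum_{n=1}^N\Tr F_h(\sqrt{A_n})+O(h^\infty),\qquad h\to0 .
\]
\end{proposition}

\section{Proof of the Trace Formula (proposition~\ref{prop:trace})}
\label{sec:trace}

The factor $e^{\ii\theta\omega^{1/3}}$ suppresses the transversal rays.
Waves close to the boundary run ahead of the boundary geodesic that they
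follow. Outside the first $N$ families they gain too much to be back at
their starting point at time $T+O(h^{2/3})$. We make these two statements
precise.

\subsection{Transversal rays}\label{sec:transversal}
We use the parametrix of Guillemin and Melrose~\cite{GM}. Over a compact
set of rays that meet $\Gamma$ only transversally, the kernel of
$e^{-\ii t\sqrt P}$ is the restriction to $M\times M$ of a finite sum of
Fourier integral operators on an extension of $M$. Their canonical
relations are the branches of the broken geodesic flow. These are analytic,
so we may use analytic generating functions.

Let $w(t)$ be the corresponding part of the wave trace, and let
$\varrho\in C_c^\infty(0,\infty)$. Apply stationary phase in $t$ and in the
radial frequency variable. Modulo $O(\omega^{-\infty})$, the integral
$\int\varrho(t)e^{\ii\omega t}w(t)\dd t$ becomes a finite sum of terms
\begin{equation}\label{eq:osc}
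 \omega^{d-1}\int_\Omega e^{\ii\omega L(z)}\alpha(z,\omega)\dd z .
\end{equation}
Here $\Omega$ is $\R^{2d-1}$ or the half-space $y\ge0$. The amplitude is a
classical symbol of order zero with compact support in $z$, and $L$ is
analytic near that support. Critical points of $L$ are periodic points of
the flow on $S^*M$, with period $L$. The null space of the Hessian
corresponds to the fixed vectors of the differential of the flow.

By resolution of singularities, each integral \eqref{eq:osc} has a complete
expansion in terms
$e^{\ii\ell\omega}\omega^{\gamma}(\log\omega)^j$, with finitely many $\ell$
and with $\gamma\to-\infty$. The coefficients are distributions applied to
the amplitude \cite[chapters 6--7]{AGV}.

\subsection{The rescaled wave equation}
Let $\gamma$ be the geodesic of $\Gamma$ starting at $z\in S^*\Gamma$. We
pull back functions to Fermi coordinates $(s,x)$ along $\gamma$, with
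$s\in\R$. If $m=1$ there is no $x$. All estimates will be uniform in $z$.

A small $\delta_0>0$ will be fixed below. A \emph{packet} at $z$ is an
$h$-dependent function $\mathbf p$ on $\Gamma$, possibly with values in
$L^2_y$, with two properties. Its semiclassical frequencies lie within
$\delta_0/4$ of $z$. It is negligible away from $\gamma(0)$, and near that
point
\[
 |(h\p_s)^i(h^{1/2}\p_x)^j\mathbf p|\le
 C_{ijl}\,h^{-m}\big(1+|s|/h+|x|/h^{1/2}\big)^{-l}
\]
for all $i,j,l$. Semiclassical pseudodifferential operators preserve
packets, also when their symbols are operator-valued. In particular this
is true of $\Pi=\sum_{n\le N}U_nU_n^*$. For an $L^2_y$-valued packet let
\begin{equation}\label{eq:u}
 u=1_{t>0}\frac{\sin(t\sqrt P)}{\sqrt P}(1-\Pi)\mathbf p .
\end{equation}
It is polynomially bounded in $H^1_{loc}$. It solves the wave equation with
the source $(1-\Pi)\mathbf p$ concentrated at $t=0$.

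For $h^{2/3}\le\delta\le\delta_0$ put
\[
 s=t+\delta S,\quad x=\delta^{1/2}X,\quad y=\delta Y,\qquad
 k=h/\delta,\quad\hbar=h/\delta^{3/2}\le1 .
\]
Note that $O(k^\infty)=O(h^\infty)$. We quantize the tangential variables
$(t,S,X)$ with Planck constant $k$, and call the dual variables
$(\tau,\xi,\Xi)$. The source is microlocalized at $t=S=X=\Xi=0$. After
absorbing the density of $\Gamma$, the operator
$h^2\delta^{-1}(\p_t^2+P)$ has the form
\[
 \fL(u,v)=(\hbar D_Yu,\hbar D_Yv)+(\mathcal Ru,v)+k^2(\sigma u,v)_{Y=0}.
\]
The operator $\mathcal R$ is tangential and symmetric. Its principal symbol
is $p+Y\hat r$, where
\begin{align*}
 p&=2\tau\xi-\delta\tau^2+\Xi^2+X^2\xi^2\,\mathcal G(t+\delta S,\delta^{1/2}X),\\
 \hat r&=y^{-1}(r(y)-r_0)(t+\delta S,\delta^{1/2}X;\xi,\delta^{1/2}\Xi)\ge c\,\xi^2
\end{align*}
and $\mathcal G$ is smooth. We write $\fl=\eta^2+p+Y\hat r$, with $\eta$
standing for $\hbar D_Y$, and
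\[
 \|v\|_*=\|(1+Y)^{1/2}v\|+\|\hbar D_Yv\| .
\]

Our cutoffs are operators $\Op(q)$ with symbols
$q(t,S,X,\tau,\xi,\Xi,\zeta)$, where $\zeta$ is quantized as $kG$. The
symbols are compactly supported in the tangential variables and independent
of $\zeta$ for large $|\zeta|$. In $Y$ such an operator is a superposition
of dilations $e^{\ii\upsilon G}$. We cut off to $|\upsilon|\le k^{1/2}$,
which changes the symbol by $O(k^\infty)$.

In the variable $\log Y$ these are ordinary properly supported
semiclassical operators. This governs their commutators with $\mathcal R$
and with powers of $Y$. From
$D_Ye^{\ii\upsilon G}=e^{\upsilon}e^{\ii\upsilon G}D_Y$ we get
\[
 D_Y\Op(q)=\Op(q-\ii k\p_\zeta q+O(k^2))D_Y .
\]
On boundary values $\Op(q)$ acts as a tangential operator with symbol
$q|_{\zeta=0}+O(k)$. Moreover
$k^2\|v|_{Y=0}\|^2\le Ck\|v\|_*^2$, so the boundary term in $\fL$ is always
of lower order.

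Below, $\tilde Q$ denotes a cutoff equal to one near the support of $q$.
For $\alpha=\alpha_0+\alpha_1Y+\alpha_2\eta^2$ let $\alpha[v]$ be the sum of
the quadratic forms of $\Op(\alpha_0)$, $\Op(\alpha_1)$ and $\Op(\alpha_2)$
on $v$, $Y^{1/2}v$ and $\hbar D_Yv$, respectively. For real $q$ and
$Q=\Op(q)$ the rules above give
\begin{equation}\label{eq:comm}
 \frac{\ii}{k}\big(\fL(Qu,u)-\fL(u,Qu)\big)
 =(Hq)[u]+O(k)\|\tilde Qu\|_*^2+O(k^\infty),
\end{equation}
where
\[
 Hq=\{p+Y\hat r,q\}+\big(2\eta^2-Y\p_Y(Y\hat r)\big)\p_\zeta q
\]
and the bracket is tangential.

\subsection{Waves near the boundary do not return}
The next lemma is a positive commutator estimate in the style of Melrose
and Sj\"ostrand~\cite{MS} and Vasy~\cite{V}, made uniform in $\delta$.

\begin{lemma}\label{lma:noreturn}
There are $y_0,c,\delta_0>0$ with the following property. Let $C_1\ge1$,
put $\delta_1=C_1h^{2/3}$, and let $N$ be large depending on $C_1$. Let $q$
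be independent of $\zeta$ and supported where
\[
 |t-T|,\,|S|,\,|X|,\,|\Xi|\le c,\qquad\tfrac12\le\xi\le2 .
\]
Then $\Op(q)u=O(h^\infty)$ in $L^2(y<y_0)$ in each of these cases:
\begin{enumerate}
\item[(i)] $\delta_1\le\delta\le\delta_0$, and $\frac12\le|\tau|\le2$ on the
support of $q$;
\item[(ii)] $\delta=\delta_1$, and $|\tau|\le2$ on the support of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each step we prove an estimate of the type
$\|Qu\|_*\le Ck^{1/2}\|\tilde Qu\|_*+O(k^\infty)$. Iteration over nested
cutoffs then makes $Qu$ negligible. We work over a fixed compact set of
tangential variables that lies in $\xi>0$ and misses $\{t=S=0\}$. There the
source is negligible. The set will be determined in step~4, and $\delta_0$
is chosen after it. With $v=Qu$, the equation gives
\begin{equation}\label{eq:basic}
 |\fL(v,v)|\le Ck\|\tilde Qu\|_*^2+O(k^\infty).
\end{equation}

\emph{Step 1: elliptic regions.} Where $p+Y\hat r\geq c'(1+Y)$ with
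$c'>0$, G\aa rding's inequality and \eqref{eq:basic} give the estimate. This
holds in the part $y\ge y_0/2$ of the collar if $\delta_0$ is small. Cutoffs
in $y$ cost only $\hbar\delta\le k$. We may thus replace $u$ by a function
supported in $y<2y_0$ that equals $u$ in $y<y_0$. The same argument proves
(i) for $\tau>0$.

\emph{Step 2: localization in $\zeta$.} Fix $\zeta_0>0$ and let $q$ vanish
for $|\zeta|\le\zeta_0/2$. Since $kYD_Y=\delta^{1/2}Y\hbar D_Y$, we have
\[
 \|v\|\le C\zeta_0^{-1}\delta^{1/2}\|(1+Y)v\|_*+O(k^\infty).
\]
On the other hand, $p$ is bounded, $\hat r$ is bounded below and
$\hbar\le1$. Hence
\[
 \operatorname{Re}\fL(v,(1+Y)^2v)\ge c'\|(1+Y)v\|_*^2-C\|v\|^2-O(k^\infty).
\]
The left side is at most $Ck\|(1+Y)\tilde Qu\|_*^2+O(k^\infty)$. For small
$\delta_0$ we conclude that $u$ is negligible in $|\zeta|\ge\zeta_0$.

\emph{Step 3: case (ii).} The function $U_n^*u$, $n\le N$, solves a wave
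equation for $A_n$ and vanishes for $t<0$. Its source is the image of
polynomially bounded data under smoothing operators. So $\Pi u$ is
negligible in $\xi>0$. Here $\hbar=C_1^{-3/2}$ is fixed, and $\Pi$ is a
tangential $k$-pseudodifferential operator with operator-valued symbol.
Thus $\|\Pi v\|\le Ck\|\tilde Qu\|+O(k^\infty)$.

Up to $o(1)$, the symbol of $\Pi$ is the projection onto the first $N$
eigenfunctions of $\hbar^2D_Y^2+2\,\II(\dot\gamma(t))\xi^2Y$. On the
orthogonal complement this operator is at least
$a_{N+1}(2\hbar\,\II\,\xi^2)^{2/3}$. For small $y_0$ we also have
$\hat r\ge\II\,\xi^2$. If $N$ is large, the lower bound dominates $|p|$.
Freezing coefficients on the support of $q$, which we may take small, we
obtain
\[
 \fL(v,v)\ge c'\|v\|_*^2-C\|\Pi v\|^2-O(k^\infty).
\]
Together with \eqref{eq:basic} this proves (ii).

\emph{Step 4: case (i) for $\tau<0$.} Let $Z=S+2\zeta/(3\xi)$. We have
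$\xi\p_\xi\hat r=2\hat r+O(\delta^{1/2})$ and $Y\p_Y\hat r=O(y_0)\hat r$.
Therefore
\begin{equation}\label{eq:drift}
\begin{split}
 \xi HZ-\tfrac76\fl={}&\tfrac16(-p+Y\hat r+\eta^2)\\
 &+O(X^2+\Xi^2)+O(y_0)Y\hat r+O(\delta^{1/2})(1+Y).
\end{split}
\end{equation}
The main term is positive when $p<0$. This is the drift that prevents the
return. Modulo $O(\delta^{1/2})(1+Y)$ we also have
\begin{gather*}
 Ht=2\xi,\qquad H\xi=0,\qquad H\tau=O(X^2+Y),\\
 HS=2\tau+O(X^2+Y),\qquad H(X^2+\Xi^2)=O(X^2+\Xi^2),
\end{gather*}
with constants depending only on the range of $\xi$.

Put $t'=T+1-t$, and let $\psi_i$ run over the functions
\begin{gather*}
 t',\qquad 1+t'\pm\log\xi,\qquad 1+C_2t'\pm\log(-\tau),\\
 \eps_1e^{C_2t'}-X^2-\Xi^2,\qquad 1+C_3t'+S,\qquad c_1(t-T/2)-Z .
\end{gather*}
The set $\mathcal U=\{\text{all }\psi_i\ge0,\ t\ge-1,\ |\zeta|\le2\zeta_0\}$
is compact, and the range of $\xi$ on it depends only on $T$. We claim that
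there are smooth multipliers $\mu_i$ such that on $\mathcal U$
\begin{equation}\label{eq:escape}
 -H\psi_i+\mu_i\fl=\alpha_0+\alpha_1Y+\alpha_2\eta^2,\qquad
 \alpha_0,\alpha_1,\alpha_2\ge c'>0 .
\end{equation}
For the third pair of functions take $\mu_i=C/|\tau|$. Then $\mu_ip$ is
bounded in terms of the range of $\xi$, once $\eps_1$ and $\delta_0$ are
small. So a large $C_2$ works, and this fixes the range of $\tau$. For the
fifth take $\mu_i=3/\xi$ and $C_3$ large. For the last take
$\mu_i=-7/(6\xi)$ and use \eqref{eq:drift}, with $y_0$, $c_1$ and $\eps_1$
small. For the others a small positive constant works.

Next choose $\zeta_0$ and $c$ small. By the last function, $\mathcal U$
misses $\{t=S=0\}$. All $\psi_i$ are positive at the points in (i) with
$\tau<0$ and $|\zeta|\le2\zeta_0$. Finally choose $\delta_0$.

Apply \eqref{eq:comm} with the symbol
$\chi_1(t)^2\chi_2(\zeta)^2\prod_ie^{-2/\psi_i}$, extended by zero where
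some $\psi_i\le0$. Here $\chi_1,\chi_2$ cut off to $t\ge-1$ and
$|\zeta|\le2\zeta_0$. Their derivatives are supported in $t<0$ and
$|\zeta|>\zeta_0$, where $u$ is negligible. The other terms in the
derivative of the symbol are $\sum_i\beta_i^2H\psi_i$, with the smooth
functions $\beta_i=\sqrt2\,\psi_i^{-1}\chi_1\chi_2\prod_je^{-1/\psi_j}$. The
left side of \eqref{eq:comm} is negligible by the equation, and so is
$\fL(u,\Op(\mu_i\beta_i^2)u)$. Hence
\[
 \sum_i(-H\psi_i+\mu_i\fl)[\Op(\beta_i)u]\le Ck\|\tilde Qu\|_*^2+O(k^\infty).
\]
By \eqref{eq:escape} and G\aa rding's inequality, the left side controls
$\sum_i\|\Op(\beta_i)u\|_*^2$. We iterate, subtracting increasing small
constants from the $\psi_i$. With step~2 this proves (i).
\end{proof}

\subsection{Proof of proposition~\ref{prop:trace}}
Let $\Theta=\chi_0(y)\beta(h^2\Delta)$. Here $\chi_0=1$ near $0$ and
$\chi_0$ is supported in $y<y_0$. The function $\beta$ equals one near $1$
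and is supported within $\delta_0/10$ of $1$. We take the support of $\psi$
so small that $\beta(\omega^2)=1$ near it. Integration by parts shows that
the Fourier transform of $F_h$ is negligible outside
$|t-T|\le C_0h^{2/3}$, where $C_0$ depends only on $\theta$. We split the
trace according to
\[
 1=(1-\Theta)+\Pi\Theta+(1-\Pi)\Theta .
\]

At the frequencies in question, $1-\Theta$ vanishes near the glancing set.
By lemma~\ref{lma:rays}(a), section~\ref{sec:transversal} applies. The
cutoff only makes the amplitudes depend smoothly on $h\omega$. Up to any
power of $h$, the first part is then a finite sum of integrals
\[
 \int\psi_1(h\omega)\,\omega^\gamma(\log\omega)^j
 e^{\ii(\ell-T)\omega+\ii\theta\omega^{1/3}}\dd\omega,
 \qquad\psi_1\in C_c^\infty(0,\infty).
\]
These are $O(h^\infty)$, also for $\ell=T$, because $\theta\ne0$.

Let $A_n\phi=\omega^2\phi$ with $\|\phi\|=1$. Then $U_n\phi$ is an
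$O(\omega^{-\infty})$ quasimode of $P$. Also, $\Theta U_n\phi$ is negligible
unless $h\omega$ is near $1$, and it equals $U_n\phi+O(h^\infty)$ when
$\psi(h\omega)\ne0$. Summing over an eigenbasis shows that the second part
is $\sum_{n\le N}\Tr F_h(\sqrt{A_n})+O(h^\infty)$.

For the third part, work in charts on $\Gamma$ and use a quadratic
partition of unity in frequency into sectors of angle $h^{1/2}$. Applied to
point masses, the pieces produce packets. Thus $\beta(h^2\Delta)$ is, up to
a negligible error, a superposition of operators
$\mathbf p\otimes\bar{\mathbf p}'$ of polynomially bounded total mass. In
each of them $\mathbf p$ and $\mathbf p'$ are scalar packets at the same
point $z$. Since $F_h(\sqrt P)$ has rank $O(h^{-d})$, it suffices to show
that
\[
 \big(F_h(\sqrt P)(1-\Pi)(\mathbf p\otimes f_1),\mathbf p'\otimes f_2\big)=O(h^\infty)
\]
uniformly for unit vectors $f_1,f_2\in L^2(0,y_0)$.

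By Fourier inversion, this is the pairing of the wave \eqref{eq:u} with
$\Upsilon(t)\,\mathbf p'\otimes f_2$. Here $\Upsilon$ is concentrated in
$|t-T|\le C_0h^{2/3}$ and consists of waves $e^{-\ii\omega t}$ with
$h\omega\in\operatorname{supp}\psi$. Since $\Phi^Tz=z$, we may regard
$\mathbf p'$ as a packet at $s=T$. The frequency $hD_t$ of the test
function, taken at fixed $s-t$, is at most $\delta_0/2$ in absolute value.
In the rescaled variables this frequency is $\delta\tau$.

Decompose the test function dyadically in this frequency, the lowest piece
having size $\delta_1$. In the variables belonging to its own scale
$\delta$, each piece is microlocalized at $t=T$, $X=\Xi=0$,
$|S|\le2C_0/C_1$, with $\xi$ near $1$ and $\tau$ as in (i) or (ii). Choose
$C_1>2C_0/c$ and apply lemma~\ref{lma:noreturn} to the $O(\log(1/h))$
pieces. \qed

\section{Proof of Spectral Uniqueness}\label{sec:unique}

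We now assume the hypotheses of theorem~\ref{thm:main}. By the heat trace,
$M$ and $B$ have the same dimension and volume, and
$\vol\Gamma=\vol\Gamma_0$. Let $T$ be the length of a great circle of
$\Gamma_0$.

\subsection{Periodicity of the boundary}

\begin{lemma}
We have $\Phi^T=\mathrm{id}$ on $S^*\Gamma$.
\end{lemma}

\begin{proof}
For $d=2$ this says that $\Gamma$ has length $T$. Let $d=3$. In the model,
the periodic rays with many reflections and with length near $T$ are the
regular polygons that wind once. The length of a short chord is a strictly
concave function of its opening angle, since its derivative is the angular
momentum. So the lengths $\ell_j$ of the $j$-gons increase strictly to $T$.

The opening angle has nonzero derivative in $\vartheta$. Hence for large
$j$ the $j$-gons fill a connected clean fixed point manifold of dimension
four. By lemma~\ref{lma:rays}(c) no other periodic ray has length $\ell_j$.
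The clean trace formula \cite{GM} (compare \cite[section 2.4]{HIK1}) shows
that the Fourier transform of the wave trace, localized near $\ell_j$, has
exact order $\omega^{3/2}$.

Now consider $(M,g)$. Fix a large $q_0$ and take $j$ so large that
$\ell=\ell_j$ avoids the finite set of lemma~\ref{lma:rays}(c). Then $\ell$
is not a period of $\Phi$, so the part of the trace near the glancing set is
smooth near $\ell$ by propagation of singularities~\cite{AM}. The remaining
part is a sum of integrals \eqref{eq:osc} in five variables. We localize so
that $\ell$ is the only critical value.

All periodic rays of length $\ell$ have $q>q_0$ reflections. By
lemma~\ref{lma:rays}(b), the Hessian of $L$ is nonzero at each critical
point. At a critical point with $y=0$ its restriction to $\{y=0\}$ is
nonzero too, because the flow direction is transversal and lies in its
kernel. Stationary phase in one variable leaves $\omega^{3/2}$ times an
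oscillatory integral in four variables. Away from critical points,
\eqref{eq:osc} is $O(\omega)$.

The $q$-periodic points form an analytic subset of the connected
three-manifold $\Sigma_{q,\ell}$. Suppose that this subset is proper for
every $q$. Then the critical set has dimension at most three. The remaining
integral tends to zero by the Riemann--Lebesgue lemma, which contradicts
isospectrality. So for some $q>q_0$ all of $\Sigma_{q,\ell_j}$ is
$q$-periodic. Let $q_0,j\to\infty$ and use lemma~\ref{lma:rays}(a).
\end{proof}

\subsection{Spectral invariants}
The next lemma is the reason for assuming $d\le3$.

\begin{lemma}\label{lma:weyl}
Let $V=\nabla^*v\nabla+W$, where $v$ is a real symmetric tensor and $W$ is a
function on $\Gamma$. For $\chi_1\in C_c^\infty(0,\infty)$,
\[
 \Tr\big(\chi_1(h^2\Delta)V\big)
 =(2\pi)^{-m}\int_{T^*\Gamma}\chi_1(h^2r_0)\big(v(\xi,\xi)+W\big)\dd x\dd\xi+O(h^\infty).
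\]
\end{lemma}

\begin{proof}
For $m=1$ this is Poisson summation. For $m=2$, Mellin inversion expands the
left side according to the poles of $\Tr(V\Delta^{-z})$. The heat trace
$\Tr(Ve^{-t\Delta})$ expands in $t^{-2},t^{-1},1,t,\dots$, and only the two
negative powers produce poles. By invariance theory, $\nabla^*v\nabla$
contributes to the $t^{-1}$ term a universal multiple of
$\int K_\Gamma\tr v$, where $K_\Gamma$ is the Gauss curvature. The multiple
is zero because $\Tr(\Delta e^{-t\Delta})$ has no $t^{-1}$ term.
\end{proof}

Fix $\chi\in C_c^\infty(\R)$ that equals one near $0$ and is non-increasing
on $[0,\infty)$.

\begin{proposition}\label{prop:inv}
For any choice of whispering pairs there is a constant $C$, independent of
$n$, such that
\begin{equation}\label{eq:inv}
 \Tr\chi(h^2A_n)-\Tr\chi(h^2\lambda_n(\Delta))=C+O(h^\infty)
 \qquad\text{for every }n .
\end{equation}
\end{proposition}

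\begin{proof}
Since the flow is periodic, $e^{-\ii T\sqrt\Delta}$ is a constant
$e^{-\ii\alpha}$ plus a pseudodifferential operator of order
$-1$~\cite{DG}. We average as in~\cite{W}. The difference
$\sqrt{A_n}-\sqrt\Delta$ has order $\frac13$ and symbol $a_nb/(2|\xi|)$. Put
\[
 \bar b(z)=\frac12\int_0^Tb(\Phi^tz)\dd t,\qquad z\in S^*\Gamma .
\]
By Egorov's theorem, $e^{\ii t\sqrt\Delta}e^{-\ii t\sqrt{A_n}}$ solves an
evolution equation with a pseudodifferential generator of order $\frac13$.
We solve it in $S^0_{2/3,1/3}$, where each correction gains
$|\xi|^{-1/3}$. It follows that
$\exp(-\ii(T\sqrt{A_n}-\theta A_n^{1/6}))$ has the symbol
\begin{equation}\label{eq:symbol}
 e^{-\ii(a_n\bar b-\theta)|\xi|^{1/3}}\big(e^{-\ii\alpha}+S^{-1/3}_{1,0}\big).
\end{equation}
Integrate first in $|\xi|$. We find that $\Tr F_h(\sqrt{A_n})=O(h^\infty)$ if
$a_n\bar b\ne\theta$ everywhere. In general, dominated convergence gives
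\[
 h^m\Tr F_h(\sqrt{A_n})\to C_\psi e^{-\ii\alpha}\vol\{a_n\bar b=\theta\},
\]
with $C_\psi>0$ for $0\le\psi\not\equiv0$.

For the model, $\bar b$ is a constant $\bar b_0$. Apply
proposition~\ref{prop:trace} to both manifolds with $\theta=a_1\bar b_0$.
Some set $\{a_n\bar b=\theta\}$ must have positive measure. So the analytic
function $\bar b$ is constant, and $\bar b\le\bar b_0$. (For $m=1$ it is
constant in any case.) Taking $\theta=a_1\bar b$ gives $\bar b=\bar b_0$.
It also shows that $\alpha$ has the model value, which we fix as $(m-1)\pi$.

Let $\omega_{n,k}^2$ be the eigenvalues of $A_n$ in increasing order, and
put $\varphi_n(\omega)=T\omega-a_n\bar b\,\omega^{1/3}-\alpha$. Apply
proposition~\ref{prop:trace} with the period $jT$ and $\theta=ja_n\bar b$.
Only the $n$th term survives. Hence the sums
\begin{equation}\label{eq:sums}
 \sum_k\psi(h\omega_{n,k})e^{-\ii j\varphi_n(\omega_{n,k})}
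\end{equation}
agree with those of the model modulo $O(h^\infty)$ for all $j\ge1$. By
rescaling $h$ and a partition of unity, this holds for all
$\psi\in C_c^\infty(0,\infty)$. By \eqref{eq:symbol},
\begin{equation}\label{eq:cluster}
 \varphi_n(\omega_{n,k})=2\pi l(k)+O(\omega_{n,k}^{-1/3}),\qquad l(k)\in\mathbb Z .
\end{equation}
So $\sum_k\psi(h\omega_{n,k})(1-e^{-\ii\varphi_n(\omega_{n,k})})^j=O(h^{j/3-m})$
for both manifolds. Expanding this for large $j$ shows that the sums
\eqref{eq:sums} also agree for $j=0$.

For large $k$ the integer $l(k)$ does not depend on $n$. Indeed,
\eqref{eq:cluster} holds uniformly for the operators $(1-t)\Delta+tA_n$,
$0\le t\le1$, with $ta_n$ in place of $a_n$. Their ordered eigenvalues are
continuous in $t$, so $l(k)$ is determined by $\Delta$.

The model frequencies form a symbol $\Omega_n(l)$ in the degree $l$ of
spherical harmonics. The difference $2\pi\Omega_n^{-1}-\varphi_n$ has an
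expansion in negative powers of $\omega^{1/3}$. Thus
\[
 \sum_k\psi(h\omega_{n,k})\big(1-\cos2\pi\Omega_n^{-1}(\omega_{n,k})\big)
\]
can be expanded in the sums \eqref{eq:sums} with $j=0,1$. It vanishes for
the model, so it is $O(h^\infty)$. Its terms are non-negative for
$\psi\geq0$, and therefore
\[
 \omega_{n,k}=\Omega_n(l(k))+O(k^{-\infty})
 =\Omega_n\Omega_1^{-1}(\omega_{1,k})+O(k^{-\infty}).
\]

Let $D_n(h)=\Tr\chi(h^2A_n)-\Tr\chi(h^2\lambda_n(\Delta_0))$. The function
$\chi(h^2(\Omega_n\Omega_1^{-1}\omega)^2)-\chi(h^2\omega^2)$ has an expansion
$\sum h^{i/3}\psi_i(h\omega)$ with $\psi_i\in C_c^\infty(0,\infty)$. So
\eqref{eq:sums} with $n=1$ and $j=0$ gives $D_n-D_1=O(h^\infty)$. It also
gives $D_1'=O(h^\infty)$. Hence $D_n$ is a constant independent of $n$,
modulo $O(h^\infty)$. Finally, lemma~\ref{lma:weyl} with $V=1$ shows in the
same way that replacing $\Delta_0$ by $\Delta$ only changes this constant.
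\end{proof}

\subsection{The first two normal derivatives}
From now on $\eps=h^{2/3}$.

\begin{lemma}\label{lma:base}
We have $r_1=\rho_1r_0$ and $r_2=\rho_2r_0$.
\end{lemma}

\begin{proof}
We use the pairs of lemma~\ref{lma:pairs}. Modulo $o(h^{-m}\eps^3)$, the
difference $\Tr\chi(h^2A_n)-\Tr\chi(h^2\Delta)$ is given by the phase space
integral of the Weyl symbols. Indeed, it has size $h^{-m}\eps$, and the
corrections in the Weyl calculus have relative size $h^2=\eps^3$.

By homogeneity, the volume of the sublevel sets of the symbol is computed
from $\av{t^{m/2}}$, where on $S^*\Gamma$
\[
 t+\eps ab\,t^{2/3}+\eps^2b_1t^{1/3}+\eps^3b_2=1 .
\]
Lagrange inversion gives
\begin{multline*}
 \tfrac2m(1-t^{m/2})=\eps ab+\eps^2\Big(b_1-\tfrac{3m+2}{12}a^2b^2\Big)\\
 +\eps^3\Big(b_2-\tfrac m2abb_1+\tfrac{m(m+2)}{24}a^3b^3\Big)+O(\eps^4).
\end{multline*}
In the trace, the average of the $\eps^i$ term is multiplied by
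$\int\chi'(\mu)\mu^{m/2-i/3}\dd\mu\ne0$. Since \eqref{eq:inv} holds for
infinitely many $a$, we may compare the coefficients of each nonzero power
of $a$. Put $\varpi=e/5+s$. The terms $\eps a$, $\eps^2a^2$, $\eps^2a^{-1}$
and $\eps^3a^{-3}$ show that
\begin{equation}\label{eq:four}
 \av b,\qquad\av{\tfrac8{15}e-\tfrac{3m+2}{12}b^2},\qquad
 \av\varpi,\qquad\av{\varpi^2/b}
\end{equation}
have the same values as for the warped product $\tilde g$.

For $\tilde g$ the functions $b$ and $\varpi$ are constant on $S^*\Gamma$.
So equality holds for $g$ in the Cauchy--Schwarz inequality
$\av\varpi^2\le\av b\av{\varpi^2/b}$, and
\begin{equation}\label{eq:pointwise}
 \varpi=c_*b\ \text{ on }S^*\Gamma,\qquad
 c_*=\tfrac15\rho_1^{-4/3}\big(K-(5m-3)\kappa^2\big).
\end{equation}

We claim that $\Gamma$ is umbilic. This needs proof only if $m=2$ and
$K\ne7\kappa^2$, and then $c_*\ne0$. By \eqref{eq:es}, $b\varpi$ is a
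rational function on each fiber of $T^*\Gamma$, homogeneous of degree two.
By \eqref{eq:pointwise}, its cube is $c_*^3r_1^4/r_0$. The polynomial $r_0$
is irreducible over $\R$, and its exponent in a cube is divisible by three.
So $r_0$ divides $r_1$ on each fiber, as claimed.

It follows that $\sigma=-\frac m4r_1$ and $s=-\frac m4b^2$ on $S^*\Gamma$.
Subtract the second quantity in \eqref{eq:four} from $\frac83$ times the
third. The result is $\frac{2-5m}{12}\av{b^2}$. Thus $\av{b^2}=\av b^2$, as
for $\tilde g$, and $r_1=\rho_1r_0$. Now $\cX r_1=0$ and $\sigma$ has its
model value, so \eqref{eq:pointwise} says that $r_2=\rho_2r_0$.
\end{proof}

\subsection{The higher normal derivatives}

\begin{lemma}\label{lma:step}
Let $j\ge3$. If $r_i=\rho_ir_0$ for all $i<j$, then $r_j=\rho_jr_0$.
\end{lemma}

\begin{proof}
Write $v(y)=r(y)-f^{-2}r_0=\sum_{i\ge j}y^iv_i$. The operators \eqref{eq:P}
for $g$ and $\tilde g$ have the same boundary condition, and they differ by
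\[
 V=\nabla^*v(y)\nabla+W,\qquad W=O(y^{j-2}).
\]
The ratio of their densities $J$ is $\det(1+f^2v)^{-1/2}$. By \eqref{eq:R},
$W$ is the sum of a tangential divergence, a term $O(y^{2j-2})$, and a
linear combination of $\p_y^l\tr v$, $l\le2$, with coefficients depending
only on $y$.

Run the iteration from the proof of lemma~\ref{lma:pairs}, starting with
$(\tilde U_n,\lambda_n(\Delta))$. The initial error $V\tilde U_n$ has order
$2-\frac{2j}3$. We obtain an intertwiner $\tilde U_n+U'$ with $U'$ of order
$\frac23-\frac{2j}3$. Multiplying it on the right, we arrange that
$\tilde U_n^*U'\equiv0$. Applying $\tilde U_n^*$ to the intertwining
relation gives the effective operator
\[
 \lambda_n(\Delta)+\tilde U_n^*V\tilde U_n+\tilde U_n^*VU' .
\]
The last term has order $\frac{8-4j}3$. Its principal symbol is the second
order perturbation of the eigenvalue of $D_y^2+yr_1$ by $y^jv_j$. By
scaling, this is
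\[
 v_j^2\,r_1^{-(2j+2)/3}E_j(a),
\]
with $E_j$ as in lemma~\ref{lma:airy}. To get a whispering pair we conjugate
by $(1+U'^*U')^{1/2}$. This changes the effective operator only at the lower
order $\frac{7-4j}3$.

Taylor expansion in $A_n-\lambda_n(\Delta)$ now shows that the left side of
\eqref{eq:inv} equals
\begin{equation}\label{eq:taylor}
 h^2\Tr\big(\chi'(h^2\lambda_n(\Delta))\tilde U_n^*V\tilde U_n\big)
 +h^{-m}\eps^{2j-1}\Big(C_{2j-1}\rho_1^{-1}\av{v_j^2}E_j(a)+o(1)\Big).
\end{equation}
Here $C_i$ is a positive multiple of $\int\chi'(\mu)\mu^{m/2-i/3}\dd\mu$; it
is nonzero and independent of $n$. The quadratic Taylor remainder is
$O(h^{-m}\eps^{2j})$ and has been absorbed.

Expand $V=\sum y^iV_i$. The operator $\tilde U_n$ is a function of $y$ and
$\Delta$. By cyclicity, the first term of \eqref{eq:taylor} is a sum of terms
$h^2\eps^i\Tr(\chi_{i,h}(h^2\Delta)V_i)$, with $\chi_{i,h}$ bounded in
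$C_c^\infty(0,\infty)$. By lemma~\ref{lma:weyl} it depends only on the
averages of $v(y)$ and $W(y)$.

Suppose that $j\le i\le2j-1$ and $\av{v_l}=0$ for all $l<i$. Then the average
of $W$ is $O(y^{i-2})$, and it contributes $O(h^{-m}\eps^{i+1})$. The first
term of \eqref{eq:taylor} is therefore
\[
 h^{-m}\eps^i\big(C_i\av{v_i}M_i(a)+o(1)\big).
\]
The right side of \eqref{eq:inv} is independent of $a$, and $M_i$ is not
constant. By induction, $\av{v_i}=0$ for all $i<2j-1$. Now
\eqref{eq:taylor} tends to zero, so $C=0$. The coefficient of
$\eps^{2j-1}$ gives
\[
 \rho_1\av{v_{2j-1}}M_{2j-1}(a_n)+\av{v_j^2}E_j(a_n)=0\qquad\text{for all }n.
\]
By lemma~\ref{lma:airy}(c), $\av{v_j^2}=0$.
\end{proof}

\subsection{Spectral uniqueness}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By lemmas~\ref{lma:base} and~\ref{lma:step} and analyticity,
$g=\dd y^2+f(y)^2g_\Gamma$ near $\Gamma$. Let $\tau(x)$ be the cut distance
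along the inward normal at $x\in\Gamma$. It is continuous, and normal
coordinates are valid and analytic on $\{y<\tau(x)\}$, a set of full measure
in $M$. The formula for $g$ continues to the part of this set where
$y<y_*$. Since $f(y_*)=0$, we must have $\tau\le y_*$. But
\[
 \int_\Gamma\int_0^{\tau(x)}f^m\dd y\dd x=\vol M=\vol B
 =\vol\Gamma\int_0^{y_*}f^m\dd y ,
\]
so $\tau\equiv y_*$.

If $m=2$, the planes tangent to the level sets of $y$ have curvature
$(K_\Gamma-f'^2)/f^2$. This stays bounded as $y\to y_*$, so
$K_\Gamma=f'(y_*)^2$. The same is true of $\Gamma_0$. Having the same constant
curvature and the same area, $\Gamma$ and $\Gamma_0$ are isometric. If $m=1$,
they are circles of the same length.

The level sets of $y$ are connected and their diameters tend to zero, so the
cut locus is a single point. Normal coordinates thus give an isometry between
$M$ minus this point and $B\setminus\{0\}$. It extends to the completions.
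\end{proof}

\appendix

\section{Perturbations of the Airy operator}\label{app:airy}

Let $E_j(a_n)$ be the coefficient of $t^2$ in the perturbation series of the
$n$th Neumann eigenvalue of $\cH+tY^j$. Put $\mu_j=(2j)!!/(2j+1)!!$.

\begin{lemma}\label{lma:airy}
\begin{enumerate}
\item[(a)] $M_j$ is a Laurent polynomial in $a$ with leading term
$\mu_ja^j$ and at most a simple pole. We have $M_1=\frac23a$,
$M_2=\frac8{15}a^2+\frac1{5a}$ and $M_3=\frac{16}{35}a^3+\frac35$.
\item[(b)] For $\cH+teY^2$ with the boundary condition $u'(0)=tsu(0)$, the
coefficients of $t$ and $t^2$ in the eigenvalue are $eM_2+s/a$ and
\[
 -\tfrac35e^2M_3+\tfrac2{25}e^2+\tfrac45es-\frac{(e/5+s)^2}{2a^3}.
\]
\item[(c)] For $j\ge3$, $E_j$ and $M_{2j-1}$ are linearly independent Laurent
polynomials.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve the perturbation equations explicitly, in the manner of Dalgarno and
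Lewis~\cite{DL}. Write $w=w_n$ and $[F]=\int Fw^2\dd Y$. Integrating
$(w'^2-(Y-a)w^2)'=-w^2$ gives $w(0)^2=1/a$. For a polynomial $p$ put
\[
 u=pw'-\tfrac12p'w,\qquad\cL p=2(Y-a)p'+p-\tfrac12p''' .
\]
Then $(\cH-a)u=-(\cL p)w$ and $u'(0)=-(ap(0)+\frac12p''(0))w(0)$. Green's
formula gives
\begin{equation}\label{eq:moment}
 [\cL p]=p(0)+p''(0)/(2a).
\end{equation}
Taking $p=Y^j$ yields a recursion which proves (a).

Consider a polynomial perturbation $V$ with $V(0)=0$, together with a Robin
parameter $s$. The first order coefficient is $\lambda=[V]+s/a$. The map
$\cL$ is triangular with diagonal $1,3,5,\dots$, so there is a unique
polynomial with $\cL p=V-\lambda$. By \eqref{eq:moment}, $u'(0)=sw(0)$. Thus
$u$ is the first correction to the eigenfunction. The second order
coefficient is $\int(V-\lambda)uw\dd Y+su(0)w(0)$. After an integration by
parts it equals
\begin{equation}\label{eq:second}
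 -\big[\tfrac12V'p+(V-\lambda)p'\big]+\frac{\lambda p(0)-sp'(0)}{2a},
\end{equation}
which is a Laurent polynomial in $a$. For $V=eY^2$ we have
$p=e(\frac15Y^2+\frac4{15}aY)-(e/5+s)/a$, and (b) follows.

For (c), let $V=Y^j$ and $s=0$, and suppose that $E_j=-\gamma M_{2j-1}$. We
first find $\gamma$ from the leading terms. Give $Y$ and $a$ degree one, keep
only terms of top degree, and then set $a=1$. Now $\cL$ becomes
$\cL_0=2(Y-1)\p_Y+1$, and \eqref{eq:moment} becomes $[\cL_0q]=q(0)$. With
$F=Y^j-\mu_j$ we have $\cL_0p=F$, $p(0)=0$ and $p'(0)=\mu_j/2$. A direct
computation gives
\[
 \tfrac12F'p+Fp'=FF'-\tfrac12\cL_0(Fp').
\]
The last term of \eqref{eq:second} has lower degree. So the leading
coefficient of $-E_j$ is
$j\mu_{2j-1}-j\mu_j\mu_{j-1}+\frac14\mu_j^2=j\mu_{2j-1}-(j+\frac14)\mu_j^2$.
Wallis' inequalities $\frac\pi{4j+4}\le\mu_j^2\le\frac\pi{4j+2}$ yield
\begin{equation}\label{eq:gamma}
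 \gamma\ge j-\sqrt{\pi j/2}.
\end{equation}

Next take $n=1$. On the orthogonal complement of $w_1$ we have
$\cH-a_1\ge(1-a_1/a_2)\cH\ge(1-a_1/a_2)Y$. Hence
\[
 -E_j(a_1)=\sup_{u\perp w_1}\big\{2(Y^jw_1,u)-((\cH-a_1)u,u)\big\}
 \le\frac{a_2}{a_2-a_1}M_{2j-1}(a_1).
\]
Since $a_1=1.018\ldots$ and $a_2=3.248\ldots$, this gives $\gamma<1.46$. For
$j\ge4$, \eqref{eq:gamma} gives $\gamma>1.49$, a contradiction.

For $j=3$ we compare residues at $a=0$. Here
$p=\frac17Y^3+\frac6{35}aY^2+\frac8{35}a^2Y-\frac6{35}$. At $a=0$ the
polynomial in brackets in \eqref{eq:second} is
$\frac9{14}Y^5-\frac{18}{35}Y^2$. The residues of $M_2$ and $M_5$ are
$\frac15$ and $\frac6{11}$. So $E_3$ has residue
$-\frac{27}{77}+\frac9{175}$, and $\gamma=\frac{96}{175}<0.55$. But
\eqref{eq:gamma} gives $\gamma>0.82$.
\end{proof}

\end{document}
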